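\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\AA{{\cal A}}
\def\BB{{\cal B}}
\def\CC{{\cal C}}
\def\EE{{\cal E}}
\def\GG{{\cal G}}
\def\LL{{\cal L}}
\def\TT{{\cal T}}
\def\ind{{\bf 1}}
\def\xb{\bar\xi}
\newcommand{\bra}[1]{\langle #1\rangle}
\newcommand{\fin}{\hspace*{\fill}\rule{2mm}{2mm}\par\medskip}
\newcommand{\head}[1]{\par\medskip\noindent{\bf #1}}

\begin{document}

\begin{center}
{\Large\bf BROWNIAN MOTION IN A RANDOM SCENERY CONDITIONED ON A LARGE DEVIATION: ONE ISLAND OR TWO.}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip
{\bf Abstract.}
{\small Let $X_t=\int_0^t\xi(B_s)\,ds$, where $B$ is a Brownian motion in dimension $d\le3$ and the scenery $\xi$ takes bounded, centered, i.i.d.\ values on unit cubes. We describe how the deviation $X_t\ge yt$ occurs. In the annealed setting, we find an asymptotic equivalent of its probability, and the limit law of the conditioned scenery and path. In the quenched setting, we expand the logarithm of the probability down to its first random term, of order $t/(\log t)^{1+2/d}$, and identify the limit law of that term. The conditioned path lives either on one island or successively on two distant islands, and both cases have positive limiting probability. The results cover every scenery and every $y$ between $0$ and ${\rm esssup}\,\xi$ when $d=1$. When $d=2,3$, they cover every such $y$ for a class of sceneries containing the symmetric Bernoulli and uniform laws, and small $y$ for every scenery.}

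\medskip
Precise large deviations. Random scenery. Localization. Poisson approximation.

\section{Introduction.}

Let $\{\xi(j),j\in\Z^d\}$ be bounded, centered i.i.d.\ random variables, and put $\xi(x)=\xi([x])$ for $x\in\R^d$. Given an independent Brownian motion $B$, the functional
\[
X_t=\int_0^t\xi(B_s)\,ds
\]
is the continuous analogue of the random walk in random scenery of Kesten and Spitzer \cite{KS}. It is typically $o(t)$. We ask how likely the event $\AA=\{X_t\ge yt\}$ is, beyond logarithmic equivalence, and what the path does when it occurs.

Asselah and Castell \cite{AC} proved large deviations principles for $X_t/t$. The speed is $t^{d/(d+2)}$ when the scenery is averaged (annealed case), and $t/(\log t)^{2/d}$ when it is frozen (quenched case). Their lower bounds come from explicit strategies. In the annealed case, the scenery builds a favorable region of diameter $t^{1/(d+2)}$, where the path stays. In the quenched case, the path travels to favorable regions of diameter $(\log t)^{1/d}$. They left open whether the cost of using a single region is convex in $y$, and therefore let the path share its time among arbitrarily many regions. A large deviations principle does not tell whether such strategies are followed, nor how many regions are really used.

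Unbounded sceneries and smaller deviations were treated later, see \cite{GKS,AC2,FMW}. The related eigenvalue problem was studied to leading order by Merkl and W\"uthrich \cite{MW}. To our knowledge, only logarithmic results are available for $\AA$ when the scenery is bounded. More is known when the path is weighted or killed. For annealed confinement, see Sznitman \cite{Sz}, Bolthausen \cite{Bo94}, Gr\"uninger and K\"onig \cite{GK}, and, for the mean-field polaron, Bolthausen, K\"onig and Mukherjee \cite{BKM}. In quenched problems, a single island carries the path with high probability for Pareto potentials \cite{KLMS}, for doubly exponential potentials \cite{BK,BKS}, and for hard obstacles \cite{DX,DFSX}. The second island of \cite{KLMS} is needed only at exceptional times. Conditioning on an additive functional was recently analyzed by Schmidt \cite{Sc} for a deterministic confining potential.

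We now explain why conditioning in a random scenery leads to a different picture. Rescale space by $r$ and time by $r^2$, and put $n=r^d$, $\tau=t/r^2$. An {\em island} is a place where the rescaled scenery imitates an optimal profile $u$. Let $\Theta(\alpha)$ be the top of the spectrum of $\frac12\Delta+\alpha\xi(r\,\cdot)$ on an island. Staying there and collecting $y$ per unit of time costs $\tau\sup_\alpha\{\alpha y-\Theta(\alpha)\}$. We normalize $r$ so that the best $\alpha$ is close to 1.

In the annealed case $\tau$ is of order $n$, and we have to evaluate a Laplace integral around $u$. The fluctuations of the scenery form a white noise of size $n^{-1/2}$. The second order term of $\Theta$ is a quadratic form in this noise, whose mean diverges when $d=2,3$. This produces a power of $t$ depending on $y$ when $d=2$, and a factor $\exp(ct^{1/5})$ when $d=3$.

In the quenched case $n$ is of order $\log t$. We show that, for a deterministic $a$, the best islands within reach satisfy
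\[
\Theta_i\Big(1+\frac h{\sqrt n}\Big)\approx a+\frac{yh}{\sqrt n}+\frac1n\Big(g_i+h\nu_i+\frac{\sigma^2h^2}2\Big).
\]
Here the heights $g_i$ form a Poisson process and the slopes $\nu_i$ are independent Gaussian variables. If $h$ were fixed, as it is under an exponential weight, one island would win. Under the conditioning, $h$ is a Lagrange multiplier. Spending a fraction $p_i$ of the time on island $i$ earns $\tau/n$ times
\[
\min_h\sum_ip_i\Big(g_i+h\nu_i+\frac{\sigma^2h^2}2\Big)=\sum_ip_ig_i-\frac1{2\sigma^2}\Big(\sum_ip_i\nu_i\Big)^2 .
\]
It may thus pay to combine two islands whose slopes compensate each other. The gain is of the same order as the gaps between the heights and as the cost of the journey. A third island never helps, since there is only one constraint.

Several tools are borrowed. The expansion around a family of translates follows Laplace's method for manifolds of maxima \cite{Bo87}, and its formal version for a Gaussian potential is the instanton computation of Br\'ezin and Parisi \cite{BP}. The competition between Poisson heights and distance comes from \cite{KLMS,BKS}. We also use Stone's local limit argument \cite{St}, the spectral method for additive functionals \cite{HH}, and Davies' exponential weights \cite{Da}. Our proofs stop at $d=3$, because the quadratic form above is not Hilbert--Schmidt when $d\ge4$. They also need the optimal profile to be unique and nondegenerate, which we prove in the cases of Proposition \ref{reg}.

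Section 2 contains the notations and the statements. Section 3 analyzes the scenery near an island and proves the annealed theorem. Section 4 proves the quenched theorem. The proofs of the technical lemmas are collected in Section 5.

\section{Notations and results.}

{\bf The random scenery.} Throughout, $d\in\{1,2,3\}$. We write $\P$ and $\E$ for the law of the scenery and its expectation, and assume that
\[
|\xi(0)|\le1,\qquad\E[\xi(0)]=0,\qquad\E[\xi(0)^2]>0 .
\]
Let $M={\rm esssup}\,\xi(0)$ and $\Lambda(s)=\log\E[e^{s\xi(0)}]$. Let $H$ be the Legendre transform of $\Lambda$, and $I(V)=\int H(V(x))\,dx$. Since $\Lambda''\le1$, the function $H(x)-x^2/2$ is convex and nonnegative. The Wiener measure is $P_x$, and $\tilde P_0=\P\otimes P_0$.

We write $\bra{f,g}=\int fg$, $\EE(f)=\frac12\int|\nabla f|^2$, and $D(x,\ell)$ for the ball of center $x$ and radius $\ell$. For a bounded potential $V$ and an open set $D$, let
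\[
\Theta(V,D)=\sup\{\bra{V,f^2}-\EE(f):f\in H^1_0(D),\ \|f\|_2=1\},\qquad\Theta(V)=\Theta(V,\R^d).
\]

\head{The optimal profile.} For $\gamma\in\,]0,M[$, the cost of an eigenvalue $\gamma$ is
\[
S(\gamma)=\inf\{I(V):\Theta(V)\ge\gamma\}.
\]

\begin{lemma}\label{min}
The infimum is positive, finite and attained, and $\Theta(V)>\gamma$ implies $I(V)>S(\gamma)$. Up to a translation, any minimizer is $u=\Lambda'(w^2)$, where $w$ is a positive, radially decreasing solution of
\begin{equation}\label{EL}
\tfrac12\Delta w+\Lambda'(w^2)w=\gamma w .
\end{equation}
The function $w$ and its derivatives decay exponentially, and $\EE(w)=\frac d2S(\gamma)$.
\end{lemma}

Call $\gamma$ {\em regular} if the minimizer is unique up to translations, and if the kernel in $L^2$ of
\[
\LL=\tfrac12\Delta+\Lambda'(w^2)+2w^2\Lambda''(w^2)-\gamma
\]
is spanned by $\partial_1w,\dots,\partial_dw$. We then set
\[
S=S(\gamma),\qquad\kappa=\|w\|_2^2,\qquad\phi=w/\sqrt\kappa,\qquad\rho=\Lambda''(w^2),\qquad y=\bra{u,\phi^2},
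\]
and say that the level $y$ is {\em admissible}. By (\ref{EL}), $\kappa(y-\gamma)=\EE(w)=dS/2$.

\begin{prop}\label{reg}
\begin{enumerate}
\item If $d=1$, every $y\in\,]0,M[$ is admissible.
\item The same holds for $d=2,3$ if $s\Lambda''(s)/\Lambda'(s)$ is nonincreasing on $]0,\infty[$.
\item For any scenery, every small enough $y>0$ is admissible.
\end{enumerate}
\end{prop}

The condition in 2 holds if $\xi(0)$ takes two values, the larger one with probability $p\ge1/2$. Indeed, after scaling $s$, the inverse ratio is $\sum_{k\ge1}(p-(-1)^k(1-p))s^{k-1}/k!$. It also holds for the uniform law, where the ratio is $\sum_{k\ge2}c_ks^{2k}/\sum_{k\ge2}(k-1)c_ks^{2k}$ with $c_k=4^k/(2k)!$.

Both theorems involve the function
\[
b(r)=\begin{cases}
0&\mbox{if }d=1,\\[1mm]
\displaystyle\frac{\log r}\pi\int\rho w^2&\mbox{if }d=2,\\[3mm]
\displaystyle r\Big(\int_{[0,1]^6}\frac{dx\,dx'}{2\pi|x-x'|}\int\rho w^2-\frac1{24}\int\rho|\nabla w^2|^2\Big)&\mbox{if }d=3.
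\end{cases}
\]

\head{The annealed theorem.}

\begin{theo}\label{ann}
Let $y$ be admissible and $r=(t/\kappa)^{1/(d+2)}$. There is $C_a\in\,]0,\infty[$ such that, as $t\to\infty$,
\[
\tilde P_0[X_t\ge yt]\sim C_a\,r^{d(d-1)/2}\exp\Big(-\frac{d+2}2Sr^d+b(r)\Big).
\]
Under $\tilde P_0[\,\cdot\,|X_t\ge yt]$, the pair $\big(\xi(r\,\cdot),(B_{r^2s}/r)_{s\ge0}\big)$ converges in law to $(u(\cdot-Z),\beta)$. Here $Z$ has density $w/\int w$ and, given $Z$, $\beta$ is a Brownian motion started at $0$ with drift $\nabla\log w(\cdot-Z)$. Sceneries carry the weak$*$ topology of $L^\infty$, and paths the locally uniform topology.
\end{theo}

\head{The quenched theorem.} Let $R$ be the inverse of $\gamma-\frac12\Delta-u$ on $\phi^\perp$, with $R\phi=0$. The Hessian of $\Theta$ at $u$ is the nonnegative operator $Kv=2\phi R(\phi v)$. Put
\[
q(v)=\int\frac{v^2}\rho-\kappa\bra{v,Kv},\qquad\sigma^2=\bra{u,Ku},\qquad\varsigma^2=\sup_v\frac{\bra{v,Ku}^2}{q(v)},
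\]
where $v$ ranges over the nonzero even functions of $L^2$ orthogonal to $w^2$. Since $R(u\phi)$ is nonzero and orthogonal to $\phi$, both $\sigma^2$ and $\varsigma^2$ are positive. Lemma \ref{ui} below shows that $\varsigma^2<\infty$.

Let $\Pi$ be the Poisson process on $\R^d\times\R\times\R$ with intensity
\[
dz\otimes e^{-\kappa g}dg\otimes{\cal N}(0,\varsigma^2)(d\nu).
\]
A {\em route} is a finite sequence $(z_i,g_i,\nu_i)_{1\le i\le k}$ of distinct points of $\Pi$, with weights $p_i>0$ of sum 1. With $z_0=0$, its value is
\begin{equation}\label{value}
\Psi=\sum_ip_ig_i-\frac1{2\sigma^2}\Big(\sum_ip_i\nu_i\Big)^2-\sqrt{2\gamma}\sum_i|z_i-z_{i-1}| .
\end{equation}

\begin{lemma}\label{route}
Almost surely, exactly one route maximizes $\Psi$. It has one or two points, and each case has positive probability.
\end{lemma}

Let $\Psi^*$ be the maximal value. Let $z_1^*,z_2^*$ be the successive positions of the optimal route, and $p^*$ its first weight. For a route with one point, we put $z_2^*=z_1^*$ and $p^*=1$.

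\begin{theo}\label{que}
Let $y$ be admissible and $r=(d\log t/S)^{1/d}$. There are a constant $C_q\in\,]0,\infty[$ and functions of the scenery $Z_t^1,Z_t^2\in\R^d$, $p_t\in[0,1]$ with the following properties.
\begin{enumerate}
\item Define $\Psi_t$ by
\[
\log P_0[X_t\ge yt]=-(y-\gamma)\frac t{r^2}+\frac t{r^{d+2}}\Big(\frac{b(r)+\log\big(C_q\,r^{-d(d+5)/2}\big)}\kappa+\Psi_t\Big).
\]
Then, under $\P$,
\[
\Big(\Psi_t,\ \frac{r^{d+1}}tZ_t^1,\ \frac{r^{d+1}}tZ_t^2,\ p_t\Big)\xrightarrow{law}(\Psi^*,z_1^*,z_2^*,p^*).
\]
\item Let $\Delta_1=[0,p_tt]$ and $\Delta_2=[p_tt,t]$. For $i=1,2$, any bounded measurable $f$ and any $\epsilon>0$, in $\P$-probability,
\[
P_0\Big[\ \Big|\int_{\Delta_i}\Big(f\Big(\frac{B_s-Z_t^i}r\Big)-\bra{f,\phi^2}\Big)ds\Big|>\epsilon t\ \Big|\ X_t\ge yt\Big]\longrightarrow0 .
\]
\end{enumerate}
\end{theo}

Thus the conditioned path spends almost all of $\Delta_1$ within distance $O((\log t)^{1/d})$ of $Z_t^1$, and almost all of $\Delta_2$ as close to $Z_t^2$. With a probability converging to a number in $]0,1[$, both intervals have length of order $t$, and the two islands are at distance of order $t/(\log t)^{1+1/d}$ from each other.

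\head{Remark.} In the notation of \cite{AC}, the quenched rate is $J(y)=(y-\gamma)(S/d)^{2/d}$. Dilating $(u,\phi)$ and truncating $\phi$ shows that the cost ${\cal J}_1(y)$ of a single region is no larger. Hence, in cases 1 and 2 of Proposition \ref{reg}, ${\cal J}_1=J$ is convex on $]0,M[$. One island is therefore enough to leading order, and the second one cannot be detected from the rate function.

\section{Annealed asymptotics.}

From now on $\gamma$ is regular, $r\to\infty$, and
\[
n=r^d,\qquad\tau=t/r^2,\qquad\xb(x)=\xi(rx),\qquad\beta_s=B_{r^2s}/r .
\]
Then $\AA=\{\int_0^\tau\xb(\beta_s)ds\ge y\tau\}$. Sections 3.1 and 3.2 concern the scenery alone, and will serve again in the quenched case. The lemmas of this section are proved in Section 5, except Lemma \ref{center}. The letters $c,C$ denote positive constants which may change from line to line.

\subsection{Locating the islands.}

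Let ${\sf p}_s$ be the heat kernel. We measure a perturbation $v$ of the potential by
\[
\|v\|_*=\|{\sf p}_1*v\|_\infty,\qquad|v|_\phi=\|\phi v\|_{H^{-7/4}} .
\]
We write $o_v(1)$ for a quantity which tends to 0 with $\|v\|_*$, uniformly over $\|v\|_\infty\le3$.

\begin{lemma}\label{pert}
If $\|v\|_\infty\le3$, then
\begin{equation}\label{weak}
|\bra{v,fg}|\le o_v(1)\|f\|_{H^{1/4}}\|g\|_{H^{1/4}} .
\end{equation}
For $\|v\|_*$ small, $\Theta(u+v)$ is a simple eigenvalue at distance at least $c$ from the rest of the spectrum, and
\begin{equation}\label{taylor}
\Theta(u+v)=\gamma+\bra{v,\phi^2}+\tfrac12\bra{v,Kv}+o_v(1)|v|_\phi^2 .
\end{equation}
The normalized positive eigenfunction $\varphi$ satisfies $\|\varphi-\phi\|_{H^1}=o_v(1)$ and, for $\ell\ge C$,
\begin{equation}\label{loc}
\int_{|x|>\ell}\varphi^2+\Theta(u+v)-\Theta(u+v,D(0,\ell))\le C\ell^{-2}.
\end{equation}
\end{lemma}

Fix a smooth $\psi$ with values in $[0,1]$, equal to 1 on $D(0,1)$ and to 0 outside $D(0,2)$. We use two truncations of the scenery,
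\[
\xi^z=\xb(z+\cdot)\,\psi(\cdot/n^2),\qquad V^x=\xb(x+\cdot)\,\psi(\cdot/n^3).
\]
Let $(f_j)$ be a sequence of compactly supported continuous functions, dense in $L^1$, with $f_1=0$. Define
\[
I_n(V)=\max_f\Big\{\bra{f,V}-\int\Lambda(f)\Big\},
\]
where $f=f_j(\cdot-x_1)+f_k(\cdot-x_2)$ with $j,k\le n$ and $x_1,x_2\in\Z^d\cap D(0,n^4)$. Jensen's inequality on each cell of $\xb$ gives $\log\E[e^{n\bra{f,V^x}}]\le n\int\Lambda(f)$. Hence
\begin{equation}\label{chernoff}
\P[I_n(V^x)\ge a]\le n^Ce^{-na}.
\end{equation}
The next two lemmas are deterministic. They hold along arbitrary sequences of sceneries and of points $x$, so that their conclusions are uniform.

\begin{lemma}\label{rough}
Assume that $\limsup I_n(V^x)\le a$.
\begin{enumerate}
\item If $\alpha>0$, $\gamma'\in\,]0,M[$ and $\alpha^{d/2}a\le S(\gamma')$, then $\limsup\Theta(\alpha V^x)\le\alpha\gamma'$.
\item If $a=S$ and $\liminf\Theta(V^x)\ge\gamma$, then $\inf_{x'}\|V^x(x'+\cdot)-u\|_*\to0$.
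\end{enumerate}
\end{lemma}

Let $\delta_0>0$ be a small constant, which will be decreased finitely many times. Put
\[
v^z=\xi^z-u,\qquad m(z)=\bra{v^z,\nabla w^2},\qquad\CC_z=\{\|v^z\|_*\le\delta_0,\ |m(z)|\le n^{-1/2}\}.
\]
A point $z\in\R^d$ is an {\em island} if $\CC_z$ holds and $m(z)=0$.

\begin{lemma}\label{center}
Let $D=D(x,\ell)$ with $\ell\le n^2$. Assume that $I_n(V^x)\le S+o(1)$ and $\Theta(\xb,D)\ge\gamma-o(1)$. Then, for large $n$, the ball $D(x,n^3/2)$ contains exactly one island $z$. It is at bounded distance from $D$, and $\|v^z\|_*\to0$. The set of $z'\in D(x,n^3/2)$ for which $\CC_{z'}$ holds lies within $Cn^{-1/2}$ of $z$. Its volume is equivalent to $(c_1n^{d/2})^{-1}$, where $c_1$ is a constant. For such $z'$ and for $\alpha$ close to 1,
\[
|\Theta(\alpha\xi^{z'})-\Theta(\alpha V^x)|\le Cn^{-2}.
\]
\end{lemma}

\noindent{\bf Proof.} By Lemma \ref{rough}, there is $z^0$ with $\|V^x(z^0-x+\cdot)-u\|_*\to0$. If its distance to $D$ tended to infinity, (\ref{weak}) would give $\limsup\Theta(\xb,D)\le0$. The function ${\sf p}_1*u$ has a strict maximum at 0 and vanishes at infinity. So $\|v^{z'}\|_*\le\delta_0$ forces $z'-z^0$ to lie in a small fixed ball. On that ball, $m(z^0+\cdot)$ converges in $C^1$ to $e\mapsto\bra{u(e+\cdot),\nabla w^2}$. This map vanishes at 0, where its derivative is $c_0{\rm Id}$ with $c_0=\int\rho(\partial_1w^2)^2$. The inverse function theorem gives the claims on $z$ and $z'$, with $c_1=c_0^d/|D(0,1)|$. Finally, by (\ref{loc}), both eigenvalues are within $Cn^{-2}$ of $\Theta(\alpha\xb,D(z',n))$. \fin

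\subsection{Tilting the field.}

All the estimates of this section are uniform in $z\in\R^d$. Let $\P^*$ be the product measure whose density with respect to $\P$ is proportional to $\exp(n\bra{\xi^z,w^2})$. Write $v=v^z$ and $\eta=\sqrt n\,v$. Put $k_n=\E^*\bra{\eta,K\eta}$, and
\[
U=\bra{\eta,\phi^2},\qquad N=\bra{\eta,Ku},\qquad T=\bra{\eta,\nabla w^2},\qquad Y=\bra{\eta,K\eta}-k_n .
\]
The three test functions belong to $\phi H^2$. So, by (\ref{weak}),
\begin{equation}\label{lin}
|U|+|N|+|T|\le C|\eta|_\phi\le o_v(1)\sqrt n .
\end{equation}
Note that $|T|\le1$ on $\CC_z$.

\begin{lemma}\label{const}
We have $k_n=o(\sqrt n)$. There is $c_2>0$ such that, for all $F\ge0$,
\[
\E[F]=(c_2+o(1))\,e^{-nS+b(r)}\,\E^*\big[e^{-\kappa(\sqrt nU+k_n/2)}F\big].
\]
\end{lemma}

For $\alpha=1+h/\sqrt n$, we apply (\ref{taylor}) to $\alpha\xi^z-u=(\alpha\eta+hu)/\sqrt n$. Since $k_n=o(\sqrt n)$, we obtain
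\begin{equation}\label{exp}
\begin{split}
n\big(\Theta(\alpha\xi^z)-\gamma\big)-\sqrt n\,yh={}&\sqrt nU+\frac{k_n}2+\frac{\alpha^2}2Y+h(U+N)+\frac{\sigma^2h^2}2\\
&+e\,(1+|\eta|_\phi^2+h^2),
\end{split}
\end{equation}
where $e\to0$ as $\|v\|_*+|\alpha-1|+1/n\to0$.

Let $\eta_\infty$ be $\sqrt\rho$ times a white noise. Since $K$ is Hilbert--Schmidt, $U,N,T,Y$ make sense for $\eta_\infty$, with $Y$ the Wick ordered quadratic form.

\begin{lemma}\label{clt}
\begin{enumerate}
\item Under $\P^*$, $(U,N,T,Y)$ converges in law to its analogue for $\eta_\infty$, $|\eta|_\phi$ is tight, and $\|v\|_*\to0$ in probability.
\item Let $J_n$ be an interval of fixed length $l>0$, at distance $o(\sqrt n)$ from 0. Then $\sqrt n\,\P^*[\sqrt nU\in J_n]\to l\,(2\pi\int\rho\phi^4)^{-1/2}$. Conditionally on this event, part 1 holds with $\eta_\infty$ conditioned on $U=0$.
\end{enumerate}
\end{lemma}

The next lemma provides uniform integrability. It involves two quadratic forms in $\eta$,
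\[
Q_1=\sigma^{-2}(U+N)^2+|T|^2,\qquad Q_2=c_3(U^2+|T|^2).
\]

\begin{lemma}\label{ui}
If $c_3$ is large, the forms $q+\kappa Q_1$ and $q+\kappa Q_2$ are coercive on $L^2$. Moreover, if $\epsilon_0>0$ and then $\delta_0$ are small enough, the variables
\[
\Gamma_i=(1+\epsilon_0)\frac\kappa2(Y-Q_i)+\epsilon_0|Y|+\epsilon_0|\eta|_\phi^2,\qquad i=1,2,
\]
satisfy $\E^*[e^{\Gamma_i};\CC_z]\le C$ and $\sup_x\E^*\big[e^{\Gamma_i};\CC_z,\sqrt nU\in[x,x+1]\big]\le Cn^{-1/2}$.
\end{lemma}

\subsection{Proof of Theorem \ref{ann}.}

Here $\tau=\kappa n$. In this proof, a term is called negligible if it is at most $n^C\exp(-\frac{d+2}2Sn-n^{3/4})$. Note that $b(r)=o(n^{3/4})$.

\head{Step 1. Reduction to one island.} Let $D=D(0,n^2/4)$. The path leaves $D$ before $\tau$ with probability at most $Ce^{-cn^3}$. Using the spectral theorem after time 1, we have for fixed $\alpha>0$
\begin{equation}\label{crude}
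P_0[\AA,\ \beta[0,\tau]\subset D]\le C|D|^{1/2}\exp\big(\tau(\Theta(\alpha\xb,D)-\alpha y)\big).
\end{equation}
If $I_n(V^0)\le a$, take $\alpha=(S/a)^{2/d}$. By Lemma \ref{rough}, the right side is at most $\exp(-\frac d2Sn\alpha+o(n))$. Now the function
\begin{equation}\label{Fa}
\Phi(a)=a+\tfrac d2S(S/a)^{2/d}
\end{equation}
has a unique minimum, at $a=S$. Cut the range of $I_n(V^0)$ into small intervals and use (\ref{chernoff}). For each $\epsilon>0$, the sceneries with $|I_n(V^0)-S|>\epsilon$ then give a negligible contribution. By (\ref{crude}) with $\alpha=1$, so do the other sceneries with $\Theta(\xb,D)<\gamma-2\epsilon/\kappa$. This remains true if $\epsilon\to0$ slowly, and Lemma \ref{center} applies to the remaining sceneries. Hence, for any bounded $F\ge0$ and up to a negligible term,
\begin{equation}\label{gauge}
\tilde E_0[F;\AA]=(c_1+o(1))\,n^{d/2}\int_{|z|\le n^2/2}\tilde E_0[F;\AA,\CC_z]\,dz .
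\end{equation}
For these $z$, we have $\xb=\xi^z(\cdot-z)$ on $D$. So we may replace $\xb$ by $\xi^z(\cdot-z)$ in the definition of $\AA$.

\head{Step 2. Integration over the path.} Put ${\sf J}(V)=\sup_\alpha\{\alpha y-\Theta(\alpha V)\}$, and let $P_x^w$ be the law of Brownian motion with drift $\nabla\log w$. We use the following estimate of Bahadur--Rao type \cite{BR}.

\begin{lemma}\label{br}
Let $|V|\le1$, $\|V-u\|_*\le\delta_0$, and $\AA_V=\{\int_0^\tau V(\beta_s)ds\ge y\tau\}$. Then
\[
\sqrt\tau\,e^{\tau{\sf J}(V)}P_x[\AA_V]\le C(e^{-c|x|}+e^{-c\tau}).
\]
If $F$ is a bounded function of the path on a fixed time interval, then as $\tau\to\infty$ and $\|V-u\|_*\to0$,
\[
\sqrt\tau\,e^{\tau{\sf J}(V)}E_x[F;\AA_V]\longrightarrow\frac{\phi(x)\int\phi}{\sigma\sqrt{2\pi}}\,E_x^w[F].
\]
\end{lemma}

\head{Step 3. Integration over the scenery.} Let $W$ be the minimum over $h$ of the left side of (\ref{exp}), minus $\sqrt nU+k_n/2$. Since $\kappa(y-\gamma)=dS/2$, Lemma \ref{const} gives
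\[
\E\big[e^{-\tau{\sf J}(\xi^z)}F;\CC_z\big]=(c_2+o(1))\,e^{-\frac{d+2}2Sn+b(r)}\,\E^*[e^{\kappa W}F;\CC_z].
\]
The left side of (\ref{exp}) is convex in $h$. So Lemma \ref{clt} shows that $W-Y/2+(U+N)^2/(2\sigma^2)$ tends to 0 in $\P^*$-probability. To dominate $W$, take $h=-(U+N)/\sigma^2$ in (\ref{exp}). By (\ref{lin}), $\alpha-1=o_v(1)$. For $\delta_0$ small we get $(1+\epsilon_0)\kappa W\le\Gamma_1+C$ on $\CC_z$. Thus $e^{\kappa W}\ind_{\CC_z}$ is uniformly integrable. Its $\P^*$-mean converges, uniformly in $z$, to a constant in $]0,\infty[$.

Take now $F=F_1(\xb)F_2(\beta)$ in (\ref{gauge}), with $F_1$ continuous and $F_2$ as in Lemma \ref{br}. Under $\P^*$ we have $\|v^z\|_*\to0$, so that $\xb\to u(\cdot-z)$ for fixed $z$. The first bound of Lemma \ref{br} allows us to pass to the limit in the integral over $z$. We find that $\tilde E_0[F;\AA]$, divided by $n^{(d-1)/2}e^{-\frac{d+2}2Sn+b(r)}$, converges to a positive constant times
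\[
\int w(z)\,F_1(u(\cdot-z))\,E_{-z}^w[F_2(z+\beta)]\,dz .
\]
Both statements of the theorem follow. \fin

\section{Quenched asymptotics.}

Here $t^d=e^{nS}$, and we put $L=\tau/n$. Note that $L$ is exponentially large in $n$.

\subsection{The Poisson process of islands.}

Given a level $a$, the {\em mark} of a point $z$ is the convex function
\[
\GG_z(h)=n\Big(\Theta\big((1+h/\sqrt n)\,\xi^z\big)-a\Big)-\sqrt n\,yh .
\]
We also write $\GG_{g,\nu}(h)=g+h\nu+\sigma^2h^2/2$.

\begin{lemma}\label{intensity}
There is $C_q\in\,]0,\infty[$ with the following property. Let $h_0,g_0>0$, and let $F\ge0$ be a bounded continuous function on $C[-h_0,h_0]$, vanishing on the functions whose maximum is at most $-g_0$. If $a=\gamma+o(n^{-1/2})$, then uniformly in $z$,
\[
\frac{c_1n^{d/2}\,\E[F(\GG_z);\CC_z]}{C_q\,n^{(d-1)/2}\,e^{-nS+b(r)-\kappa n(a-\gamma)}}\longrightarrow\int F(\GG_{g,\nu})\,e^{-\kappa g}dg\,{\cal N}(0,\varsigma^2)(d\nu).
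\]
\end{lemma}

\noindent{\bf Proof.} Put $\Xi=\sqrt nU+k_n/2-n(a-\gamma)$. It differs from $\sqrt nU$ by a deterministic $o(\sqrt n)$. By Lemma \ref{const}, we must find the limit of $\sqrt n\,\E^*[e^{-\kappa\Xi}F(\GG_z);\CC_z]$.

We first discard the large values of $|\Xi|$. By the Berry--Esseen theorem, $\{\Xi\in[k,k+1]\}$ contributes at most $Ce^{-\kappa k}$. Assume next that $\Xi\in[-k-1,-k]$ with $k\ge0$, that $\CC_z$ holds, and that $F(\GG_z)>0$. Fix $\epsilon$ much smaller than $\epsilon_0$. For $\delta_0$ small, (\ref{exp}) and (\ref{lin}) give
\[
Y/2+\epsilon|Y|+\epsilon|\eta|_\phi^2\ge k-C .
\]
Moreover $|U|\le\min\{1+(k+1)/\sqrt n,\ o_v(1)\sqrt n\}$, so that $Q_2\le\epsilon k+C$. Hence $\Gamma_2\ge(1+\epsilon_0/2)\kappa k-C$. By Lemma \ref{ui}, this event contributes at most $Ce^{-\epsilon_0\kappa k/2}$.

For bounded $\Xi$ we use part 2 of Lemma \ref{clt}. In the limit, $\Xi$ is distributed as a multiple of Lebesgue measure, independently of $(N,T,Y)$, and (\ref{exp}) reads $\GG_z=\GG_{\Xi+Y/2,N}$. After the change of variable $g=\Xi+Y/2$, the limit is a constant times
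\[
\int E\big[e^{\kappa Y/2}F(\GG_{g,N});\ |T|\le1\ \big|\ U=0\big]\,e^{-\kappa g}dg .
\]
It is finite by the previous bounds. The even and odd parts of $\eta_\infty$ are independent, and $K$ preserves parity. The variable $T$ depends on the odd part only, while $U$ and $N$ depend on the even part. After conditioning and weighting, the even part is the centered Gaussian field with precision form $q$ on the even functions orthogonal to $w^2$. So $N$ has law ${\cal N}(0,\varsigma^2)$. \fin

We now choose $a$ so that the denominator in Lemma \ref{intensity} equals $L^{-d}$. Since $L=t/r^{d+2}$, this means
\[
a=\gamma+\frac{b(r)+\log(C_q\,r^{-d(d+5)/2})}{\kappa n}=\gamma+o(n^{-1/2}).
\]
The definition of $\Psi_t$ becomes $\log P_0[\AA]=-\tau(y-a)+L\Psi_t$.

Let $\Omega_t$ be the event that $I_n(V^x)\le S+n^{-1/4}$ for all $x\in\Z^d\cap D(0,n\tau)$. By (\ref{chernoff}), the sum over $x$ of the probabilities of failure is at most $n^Ce^{-n^{3/4}}$. We work on $\Omega_t$, where Lemma \ref{center} is available around any place with an eigenvalue larger than $\gamma-o(1)$.

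\begin{lemma}\label{poisson}
Fix $\ell,h_0,g_0>0$, and keep the islands $z\in D(0,\ell L)$ such that $\max_{|h|\le h_0}\GG_z(h)\ge-g_0$. The point process of the pairs $(z/L,\GG_z)$ converges in law to that of the pairs $(z,\GG_{g,\nu})$, where $(z,g,\nu)\in\Pi$, $|z|<\ell$ and $\max_{|h|\le h_0}\GG_{g,\nu}\ge-g_0$.

Moreover, outside an event of probability at most $C\sum_{k\ge k_0}2^{kd}e^{-\kappa k^2}+o(1)$,
\begin{equation}\label{shell}
\GG_z(0)\le k^2\quad\mbox{for all islands }z\in D(0,2^{k+2}L)\mbox{ and all }k_0\le k\le\log_2(3dn).
\end{equation}
\end{lemma}

\noindent{\bf Proof.} By Lemma \ref{center}, on $\Omega_t$ the measure $c_1n^{d/2}\ind_{\CC_z}dz$ gives mass $1+o(1)$ to a small neighborhood of each island that we keep. The mark varies by $O(1/n)$ on this neighborhood. Conversely, by (\ref{loc}), every $z$ for which $\CC_z$ holds and $\max\GG_z\ge-g_0$ lies in such a neighborhood of an island. Lemma \ref{intensity} therefore gives the convergence of the intensity measures on $\Omega_t$.

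Take cubes of side $n^{5/2}$ separated by corridors of width $5n^2$. The mean number of kept islands in the corridors tends to 0. The islands and marks of different cubes are independent. On $\Omega_t$, each cube contains at most one kept island, by Lemma \ref{center}. Give each cube its kept island if there is exactly one, and nothing otherwise. The Poisson limit theorem for null arrays proves the first claim.

For (\ref{shell}), use a first moment bound and Lemma \ref{intensity} at the levels $a+k^2/n$. That lemma holds along every sequence of such levels, hence uniformly in $k$. \fin

The marks are convex, so their derivatives converge too. Attach to each island the triple $(z/L,\GG_z(0),\GG_z'(0))$. Maximize (\ref{value}) over the routes with one or two islands satisfying $|z|\le\ell_tL$ and $\GG_z(0)\ge-\ell_t$. Let $z_1,z_2,p_t$ describe a maximizer, with an arbitrary choice if there is none, and set $Z_t^i=rz_i$. The proof of Lemma \ref{route} shows that the optimal route is almost surely continuous under small displacements of the points. So, if $\ell_t\to\infty$ slowly, $(z_1/L,z_2/L,p_t)$ converges to $(z_1^*,z_2^*,p^*)$ jointly with the point processes.

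By Skorokhod's theorem, we may assume that these convergences are almost sure along a given sequence of times. We say that an event $\BB$ on paths has {\em score at most} $x$ if
\[
P_0[\AA\cap\BB]\le\exp\big(-\tau(y-a)+L(x+o(1))\big).
\]

\subsection{Quenched upper bound.}

\head{Step 1. The cost of traveling.} Call {\em blocks} the balls $D(x,n)$ with $x\in[n/2d]\,\Z^d$. A quadratic partition of unity subordinate to them gives the localization formula
\begin{equation}\label{ims}
\Theta(V,D)\le\max\{\Theta(V,D'):D'\mbox{ is a block meeting }D\}+Cn^{-2}.
\end{equation}

\begin{lemma}\label{travel}
With $\P$-probability tending to 1, the following holds. Let $D=D(0,\ell)$ with $\ell\le6d\tau$, let $\|V-\xb\|_\infty\le n^{-1/4}$, and let $\theta\ge\gamma-n^{-1/4}$. Assume that $\Theta(V,D')\le\theta$ for every block $D'$ meeting $D$. Let $x_0=0$ and $x_1,\dots,x_k\in D$. Let $\BB$ be the event that $\beta[0,\tau]\subset D$ and that $|\beta_{s_j}-x_j|\le L^{2/3}$ for some integers $1\le s_1\le\dots\le s_k\le\tau$. Then
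\[
E_0\big[e^{\int_0^\tau V(\beta_s)ds};\BB\big]\le\exp\Big(\theta\tau-\big(\sqrt{2\gamma}-o(1)\big)\sum_j|x_j-x_{j-1}|+o(L)\Big),
\]
where the errors are uniform for fixed $k$.
\end{lemma}

\noindent{\bf Proof.} Fix a small $\epsilon>0$, and call a block $D'\subset D(0,n\tau)$ bad if $\Theta(\xb,D')>\epsilon$. By Lemma \ref{rough} and (\ref{chernoff}), this has probability at most $e^{-c(\epsilon)n}$. Distant blocks are independent, and there are at most $e^{Cn}$ blocks to consider. Hence, with probability tending to 1, no ball of radius $n^2$ meets more than $C(\epsilon)$ bad blocks.

Let $d_0(x,x')$ be the infimum, over the curves from $x$ to $x'$, of the length traveled outside the bad blocks. Going from the center of a ball of radius $n^2$ to its boundary costs at least $n^2-2C(\epsilon)n$. Therefore
\[
(1-o(1))|x-x'|-n^2\le d_0(x,x')\le|x-x'| .
\]
Put $f=\sqrt{2(\gamma-3\epsilon)}\,d_0(x_{j-1},\cdot)$. On a bad block, $\nabla f=0$. On any other block $D'$ meeting $D$, we have $\Theta(V+\frac12|\nabla f|^2,D')\le\gamma-\epsilon\le\theta$.

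Let ${\cal H}=\frac12\Delta+V$, with Dirichlet condition on $D$. Differentiating the squared norm of $e^fe^{s{\cal H}}g$, as in \cite{Da}, and using (\ref{ims}), we get
\[
\|e^fe^{s{\cal H}}e^{-f}\|_{2\to2}\le e^{s\Theta(V+\frac12|\nabla f|^2,D)}\le e^{s(\theta+Cn^{-2})}.
\]
Apply the Markov property at the times $1,s_1,\dots,s_k$. Use this bound between consecutive times, and the bound with $f=0$ after $s_k$. The first unit of time gives a function dominated by $C{\sf p}_1$. The radii $L^{2/3}$, the choice of the $s_j$, the norm of $\ind_D$ and the term $C\tau n^{-2}$ together cost a factor $e^{o(L)}$. Finally, let $\epsilon\to0$ slowly. \fin

\head{Step 2. The path stays within distance $O(L)$.} With $P_0$-probability at least $1-e^{-2\tau}$, the path stays in $D(0,3d\tau)$ and oscillates by less than $L^{2/3}/2$ on each unit time interval. Since $y-\gamma<1$, we may discard the other paths. Visits to a place can then be read at integer times, as Lemma \ref{travel} requires.

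Assume (\ref{shell}), and consider the paths with $2^kL\le\sup_{s\le\tau}|\beta_s|<2^{k+1}L$, where $k\ge k_0$. By Lemma \ref{center}, we may take $V=\xb$ and $\theta=a+(k^2+1)/n$ in Lemma \ref{travel}. We use $\ind_\AA\le\exp(\int_0^\tau\xb(\beta_s)ds-y\tau)$, and sum over $k$ and over the lattice points $x_1$ near the sphere of radius $2^kL$. Thus the event of leaving $D=D(0,2^{k_0}L)$ has score at most
\[
\sup_{k\ge k_0}\big(k^2+1-\sqrt\gamma\,2^k\big).
\]

Fix $\delta>0$. We choose $k_0$, then $h_0$, then $g_0$ so large that the following holds with probability at least $1-\delta$. Condition (\ref{shell}) is satisfied, and the three numbers
\begin{equation}\label{three}
\sup_{k\ge k_0}\big(k^2+1-\sqrt\gamma\,2^k\big),\qquad\max_{(z,g,\nu)\in\Pi,\ |z|\le2^{k_0+1}}g-\frac{\sigma^2h_0^2}2,\qquad-g_0
\end{equation}
are smaller than $\Psi^*$. Moreover, the points of the optimal route satisfy $|z|<2^{k_0}$ and $g>-g_0$.

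\head{Step 3. Sharing the time between islands.} Let $(z_i)_{i\in{\cal I}}$ be the islands kept in Lemma \ref{poisson} with $\ell=2^{k_0+1}$. Let $\GG_i$ be their marks, which converge to $\GG_{g_i,\nu_i}$. The balls $D_i=D(z_i,4n)$ are disjoint. Let $\pi_i$ be the fraction of $[0,\tau]$ that the path spends in $D_i$.

For $|h|\le h_0$ and $\alpha=1+h/\sqrt n$, we bring all these islands to a common level by setting
\[
V=\alpha\xb-\frac1n\sum_{i\in{\cal I}}(\GG_i(h)+g_0)\ind_{D_i},\qquad\theta=a+\frac{yh}{\sqrt n}-\frac{g_0}n+\frac C{n^2}.
\]
Let us check that $\Theta(V,D')\le\theta$ for every block $D'$ meeting $D$. Otherwise $\Theta(\xb,D')\ge\gamma-o(1)$. Lemma \ref{center} then gives an island $z$ at bounded distance from $D'$, with $\Theta(\alpha\xb,D')\le\Theta(\alpha\xi^z)+Cn^{-2}$. If $z=z_i$, then $D'\subset D_i$. If $z$ is not kept, then $D'$ meets no $D_i$, and $\GG_z(h)<-g_0$. In both cases $\Theta(V,D')\le\theta$.

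On $\AA$ we have
\[
\int_0^\tau V(\beta_s)ds\ge\alpha y\tau-L\sum_i\pi_i(\GG_i(h)+g_0).
\]
Fix a vector $p=(p_i)$ with $p_i\ge0$ and $|p|=\sum p_i\le1$. If $\pi$ is close to $p$, the path visits all the $D_i$ with $p_i>0$, in some order. Fix such an order, and let $\lambda$ be the limit of the length of the corresponding polygonal line from 0, divided by $L$. By Lemma \ref{travel}, the event that the path stays in $D$, makes visits in this order, and has $\pi$ in a neighborhood of $p$, has score at most
\begin{equation}\label{score}
\sum_ip_i\GG_{g_i,\nu_i}(h)-(1-|p|)g_0-\sqrt{2\gamma}\,\lambda+\epsilon .
\end{equation}
Here $\epsilon$ is as small as we wish if the neighborhood is small.

If $p=0$, this is $-g_0+\epsilon$. Otherwise, let $h$ minimize $\sum p_i\GG_{g_i,\nu_i}$ on $[-h_0,h_0]$. If $|h|<h_0$, then (\ref{score}) is at most $|p|\Psi-(1-|p|)g_0+\epsilon$, where $\Psi$ is the value of the route with weights $p/|p|$. If $|h|=h_0$, the same holds with $\Psi$ replaced by the second number in (\ref{three}). Hence, for $\epsilon=0$, (\ref{score}) is at most $\Psi^*$. It is strictly smaller unless $p$ and the order are those of the optimal route.

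The set of vectors $p$ is compact, and there are finitely many orders. Together with Step 2, this gives two conclusions.
\begin{itemize}
\item[(a)] The sure event has score at most $\Psi^*$.
\item[(b)] For each $\epsilon>0$, the event that $\pi$ is at distance at least $\epsilon$ from the optimal weights has a score smaller than $\Psi^*$. If the optimal route has two points, the same is true of the event that $D_1$ is visited after $D_2$.
\end{itemize}

\head{Step 4. The profile on an island.} Let $f$ be bounded with $\bra{f,\phi^2}=0$, let $i\in{\cal I}$, and put $f_i=f(\cdot-z_i)\ind_{D_i}$. For a small fixed $e>0$, (\ref{taylor}) gives $\Theta(u+ef)\le\gamma+Ce^2$. Since $\|v^{z_i}\|_*\to0$, (\ref{weak}), (\ref{shell}) and (\ref{ims}) yield
\[
\Theta(\xb+ef_i,D)\le\gamma+Ce^2+o(1).
\]
As in (\ref{crude}), it follows that
\[
P_0\Big[\AA,\ \beta[0,\tau]\subset D,\ \int_0^\tau f_i(\beta_s)ds\ge\epsilon\tau\Big]\le e^{-\tau(y-\gamma+e\epsilon-Ce^2-o(1))}.
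\]
We take $e$ small, and argue in the same way with $-f$. Since $\tau/L\to\infty$, we get a third conclusion.
\begin{itemize}
\item[(c)] The event $\{|\int_0^\tau f_i(\beta_s)ds|\ge\epsilon\tau\}$ has a score smaller than $\Psi^*$.
\end{itemize}

\subsection{Quenched lower bound.}

We treat an optimal route with two points, of weights $p_1=p^*$ and $p_2=1-p^*$. For one point, the second journey and the second stay are omitted.

\head{Step 1. A strategy.} Fix $\epsilon>0$, and put
\[
\tau_0=\frac{|z_1|+|z_2-z_1|}{\sqrt{2\gamma}}+2L^{2/3},\qquad\tau_i=p_i(\tau-\tau_0),\qquad\Theta_i(\alpha)=\Theta(\alpha\xi^{z_i}).
\]
We have $\tau_0=O(L)$ and $\Theta_i'(1+h/\sqrt n)=y+\GG_i'(h)/\sqrt n$. So there is $\alpha=1+h/\sqrt n$ such that
\begin{equation}\label{tune}
\tau_1\Theta_1'(\alpha)+\tau_2\Theta_2'(\alpha)=y\tau+\epsilon L,
\end{equation}
and $h$ converges to the minimizer of $\sum p_i\GG_{g_i,\nu_i}$. Let $\varphi_i$ be the normalized positive eigenfunction for $\Theta_i(\alpha)$, translated to $z_i$. It is bounded by a constant, and decays exponentially outside $D(z_i,2n^2)$.

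Define a law $\hat P$ on paths by concatenating three pieces for $i=1$, and then for $i=2$, with $z_0=0$:
\begin{itemize}
\item a Brownian motion with constant drift of norm $\sqrt{2\gamma}$ and total displacement $z_i-z_{i-1}$ in mean;
\item a Brownian bridge of duration $L^{2/3}$ to an independent point of density $\varphi_i^2$;
\item the stationary diffusion with drift $\nabla\log\varphi_i$, during a time $\tau_i$.
\end{itemize}

\head{Step 2. Its entropy.} With respect to $P_0$, the drifted pieces have relative entropy $\gamma\tau_0+o(L)$, and the bridges $O(L^{1/3})$. The stay at $z_i$ has entropy $\tau_i\EE(\varphi_i)=\tau_i(\alpha\Theta_i'(\alpha)-\Theta_i(\alpha))$. By (\ref{tune}), the total is
\[
{\rm Ent}=\tau(y-a)+2\gamma\tau_0-L\sum_ip_i\GG_i(h)+\epsilon L+o(L)=\tau(y-a)-L(\Psi^*-\epsilon+o(1)).
\]

\head{Step 3. It realizes the deviation.} During the stay at $z_i$, the integral of $\xi^{z_i}(\beta-z_i)$ has mean $\tau_i\Theta_i'(\alpha)$. Its variance is $O(\tau)$, by the spectral gap of Lemma \ref{pert}. By (\ref{loc}), replacing $\xi^{z_i}(\cdot-z_i)$ by $\xb$ changes this integral by $O(\tau n^{-4})$ in $L^1(\hat P)$. The bridges contribute $O(L^{2/3})$.

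For the drifted pieces, Hoeffding's inequality gives $\P[|{\sf p}_n*\xb(x)|>n^{-1/8}]\le2e^{-cn^{5/4}}$. The gradient of ${\sf p}_n*\xb$ is $O(n^{-1/2})$. So, with $\P$-probability tending to 1, $|{\sf p}_n*\xb|\le2n^{-1/8}$ on $D(0,\tau^2)$. Cut these pieces into time intervals of length $n^2$. As long as the path is in $D(0,\tau)$, the integral of $\xb$ over the next interval has conditional mean $o(n^2)$. The sum of the centered integrals has variance $O(Ln^2)$.

By (\ref{tune}) and the inequalities of Markov and Chebyshev, $\hat P[\AA]\ge1-O(n^{-3})$. The entropy inequality now gives
\[
\log P_0[\AA]\ge-\frac{{\rm Ent}+\log2}{\hat P[\AA]}=-\tau(y-a)+L(\Psi^*-\epsilon+o(1)).
\]

\head{Step 4. Conclusion.} Since $\epsilon$ and $\delta$ are arbitrary, this bound and (a) show that $\Psi_t\to\Psi^*$ in probability. This is part 1 of Theorem \ref{que}. It follows that any event with a score smaller than $\Psi^*$ has vanishing probability under $P_0[\,\cdot\,|\AA]$. By (b), under this law, the path is in $D_1$ during $[0,p_t\tau]$ and in $D_2$ during $[p_t\tau,\tau]$, except for a time $o(\tau)$. Then (c) gives part 2. \fin

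\section{Technical Lemmas.}

We begin with a compactness statement.

\begin{lemma}\label{compact}
Let $V_k\in L^2$ be uniformly bounded functions with $\Theta(V_k)\to\theta>0$. Along a subsequence, suitable translates of $V_k$ converge weak$*$ to some $V$ with $\Theta(V)\ge\theta$.
\end{lemma}

\noindent{\bf Proof.} The essential spectrum is $]-\infty,0]$, so $\Theta(V_k)$ has a positive eigenfunction in $H^2$. It is continuous and vanishes at infinity. Translate and normalize it so that its maximum is 1 and is attained at 0. By elliptic estimates, a subsequence converges locally uniformly to a bounded solution of $\frac12\Delta\varphi+V\varphi=\theta\varphi$ with $\varphi(0)=1$. For a Lipschitz $\chi$ with enough decay,
\begin{equation}\label{cut}
\bra{V,\chi^2\varphi^2}-\EE(\chi\varphi)=\theta\|\chi\varphi\|_2^2-\tfrac12\int\varphi^2|\nabla\chi|^2 .
\end{equation}
Taking $\chi=e^{-\epsilon|x|}$ gives $\Theta(V)\ge\theta-\epsilon^2/2$. \fin

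\head{Proof of Lemma \ref{min}.} A constant in $]\gamma,M[$ on a large ball shows that $S(\gamma)<\infty$. Since $I$ is weak$*$ lower semicontinuous, Lemma \ref{compact} provides a minimizer, which is not zero. If $\Theta(V)>\gamma$ and $I(V)<\infty$, then $(1-\epsilon)V$ satisfies the constraint and has a smaller cost. So $I(V)>S(\gamma)$, and any minimizer $u$ has $\Theta(u)=\gamma$.

Let $\phi$ be its normalized positive eigenfunction, and $y=\bra{u,\phi^2}\in\,]0,M[$. Then $u$ also minimizes $I$ under the linear constraint $\bra{V,\phi^2}\ge y$. Choose $\kappa>0$ with $\bra{\Lambda'(\kappa\phi^2),\phi^2}=y$. The equality case in $H(V)\ge\kappa\phi^2V-\Lambda(\kappa\phi^2)$ shows that $u=\Lambda'(\kappa\phi^2)$. Thus $w=\sqrt\kappa\phi$ solves (\ref{EL}).

Positive solutions vanishing at infinity of $\Delta w+f(w)=0$, with $f$ smooth, $f(0)=0$ and $f'(0)<0$, are radially decreasing about some point and decay exponentially \cite{GNN}. Elliptic estimates give the decay of the derivatives. Testing (\ref{EL}) against $w$ and against $x\cdot\nabla w$ gives
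\[
S(\gamma)=\EE(w)+\gamma\kappa-\int\Lambda(w^2),\qquad(d-2)\EE(w)+d\Big(\gamma\kappa-\int\Lambda(w^2)\Big)=0 .
\]
Hence $\EE(w)=\frac d2S(\gamma)$. \fin

\head{Proof of Proposition \ref{reg}.} {\em Regularity in case 1.} The first integral $\frac12w'^2=\gamma w^2-\Lambda(w^2)$ determines $w(0)$, because $\Lambda(s)/s$ is strictly increasing. So $w$ is unique. The Wronskian shows that $\ker\LL$ has dimension one. Thus every $\gamma$ is regular.

{\em Regularity in case 2.} We use Theorem 1 of \cite{LR}, which follows work of Kwong and of McLeod. Let $d\ge2$, $0<x_1<x_2$, and let $f\in C^1[0,x_2]$ vanish at $0,x_1,x_2$. Assume that $f<0$ on $]0,x_1[$ and $f>0$ on $]x_1,x_2[$, with $f'(0)<0$, $f'(x_1)>0$, $f'(x_2)<0$. Assume also that, for each $\lambda>1$, $xf'(x)-\lambda f(x)$ has exactly one zero in $]0,x_2[$, which lies in $]x_1,x_2[$. Then $\Delta w+f(w)=0$ has at most one radial solution with $0<w<x_2$ and $w,w'\to0$ at infinity. For this solution, the kernel of $\Delta+f'(w)$ is spanned by the $\partial_iw$.

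For $f(x)=2x(\Lambda'(x^2)-\gamma)$ and $s=x^2$, we have $xf'>f$, and
\[
\frac{xf'(x)}{f(x)}=1+2\,\frac{s\Lambda''(s)}{\Lambda'(s)}\cdot\frac{\Lambda'(s)}{\Lambda'(s)-\gamma}
\]
decreases strictly from $+\infty$ on the half-line where $f>0$. Multiply $f$ by $1-(x-x_2+1)_+^2$, with $x_2-1$ larger than two given solutions. All the hypotheses then hold, so every $\gamma$ is regular. The same argument applies to the cubic equation
\begin{equation}\label{cubic}
\tfrac12\Delta W+\Lambda''(0)W^3=W .
\end{equation}

{\em Regularity in case 3.} Let $\gamma\to0$. The potential $2\gamma$ on a ball of radius $C\gamma^{-1/2}$ shows that any minimizer satisfies
\begin{equation}\label{small}
\|u\|_2^2\le2S(\gamma)\le C\gamma^{2-d/2}.
\end{equation}
We may assume $d\ge2$. The function $W=\gamma^{-1/2}w(\cdot/\sqrt\gamma)$ solves $\frac12\Delta W+\tilde uW=W$, where $\tilde u=\Lambda'(\gamma W^2)/\gamma$ is bounded in $L^2$. Put $\varphi=W/\|W\|_2$. The equation and $\|\varphi\|_\infty\le C\|\varphi\|_{H^2}^{d/4}$ bound $\varphi$ in $H^2$. Since $1\le\bra{\tilde u,\varphi^2}\le C\|\varphi\|_4^2$, we have $\varphi\ge c$ on a set of measure at least $c$. The bound on $\tilde u$ then gives $\|W\|_2\le C$, while $\tilde u\le W^2$ gives $\|W\|_4\ge c$.

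Radial functions bounded in $H^2$ are relatively compact in $L^p$ for $p>2$. By the equation, $W$ therefore converges in $H^2$ to the positive radial solution of (\ref{cubic}). The implicit function theorem among radial functions gives uniqueness for small $\gamma$. The dimension of the kernel of the linearized operator is upper semicontinuous, so it equals $d$.

{\em The range of $y$.} Let $\gamma_k\to\gamma$, with $\gamma$ regular, and let $u_k$ be corresponding minimizers. Testing with $(1+\epsilon)u$ gives $\limsup S(\gamma_k)\le S(\gamma)$. By Lemma \ref{compact} and uniqueness, after translations, $u_k\to u$ weak$*$ and $I(u_k)\to I(u)$. Hence
\[
\tfrac12\|u_k-u\|_2^2\le I(u_k)-I(u)-\bra{w^2,u_k-u}\to0 .
\]
By Lemma \ref{pert}, $y$ is thus a continuous function of $\gamma$ on any interval of regular values. We have $\gamma<y<M$. Finally, by (\ref{small}) and the Gagliardo--Nirenberg inequality, for small $\gamma$,
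\[
y\le\|u\|_2\|\phi\|_4^2\le C\gamma^{1-d/4}\EE(\phi)^{d/4}\le C\gamma^{1-d/4}y^{d/4}.
\]
So $y\le C\gamma$, and the intermediate value theorem concludes. \fin

\head{Proof of Lemma \ref{route}.} Almost surely, the slopes are distinct and no three pairs $(\nu,g)$ are aligned. If three weights are positive, we can thus increase $\sum p_ig_i$ without changing $\sum p_i\nu_i$. Deleting a point of zero weight does not increase the length. Call a route {\em stable} if it has one point, or if it has two points and its weights maximize the strictly concave function (\ref{value}). Every other route is strictly beaten by a stable one.

For any $h_0$ and $x$, only finitely many points of $\Pi$ satisfy
\begin{equation}\label{finite}
g+h_0|\nu|-\sqrt{2\gamma}|z|\ge-x .
\end{equation}
Consider a stable route of length $\lambda$, and put $h=-\sum p_i\nu_i/\sigma^2$. For each of its points $j$,
\[
\Psi=\sum_ip_ig_i-\frac{\sigma^2h^2}2-\sqrt{2\gamma}\,\lambda=g_j+h\nu_j+\frac{\sigma^2h^2}2-\sqrt{2\gamma}\,\lambda,\qquad\lambda\ge|z_j| .
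\]
By the first expression, a lower bound on $\Psi$ bounds $|h|$. By the second one, it then puts all the points of the route in a set (\ref{finite}). Hence the maximum is attained.

Distinct stable routes almost surely have distinct values. If they have the same two points, this is because $|z_1|\ne|z_2|$. Otherwise one of them contains a point $j$ absent from the other, and its value is strictly increasing in $g_j$. Also, almost surely no pair has its unconstrained optimal weight equal to 0 or 1. So the maximizer is unique and, among finitely many points, depends continuously on them.

Adding to $\Pi$ finitely many independent points with densities gives a law which is absolutely continuous with respect to that of $\Pi$. Add first one point with $|z|\le1$, $|\nu|\le\sigma^2$ and $g\in[x,x+1]$, and put $h=-\nu/\sigma^2$. Any route has value at most
\[
\max_j\big(g_j+h\nu_j-\sqrt{2\gamma}|z_j|\big)+\sigma^2h^2/2 .
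\]
For large $x$, with high probability, this maximum is attained at the new point, and it is then the value of the route made of that point alone. Next, add instead two points with $|z|\le1$, $g\in[x,x+1]$, and slopes in $[x,x+1]$ and $[-x-1,-x]$. Together they achieve at least $x-3\sqrt{2\gamma}$. For large $x$, with high probability, no single point does so. \fin

\head{Proof of Lemma \ref{pert}.} Removing the frequencies larger than $k$ from $f$ and $g$ changes $\bra{v,fg}$ by at most $Ck^{-1/4}\|f\|_{H^{1/4}}\|g\|_{H^{1/4}}$. After this, $v$ may be replaced by a smooth truncation to frequencies at most $3k$, whose sup norm is at most $C(k)\|v\|_*$. This proves (\ref{weak}). So $v$ is a small form perturbation, and the min-max principle gives the gap, $\|\varphi-\phi\|_{H^1}=o_v(1)$, and $e:=\Theta(u+v)-\gamma=o_v(1)$.

Write a multiple of $\varphi$ as $\phi+f$ with $f\perp\phi$. The eigenvalue equation reads
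\[
f=R(v\phi)+R((v-e)f),\qquad e=\bra{v,\phi^2}+\bra{v\phi,f}.
\]
The operator $R$ maps $H^{s-2}$ to $H^s$ for $0\le s\le2$. By (\ref{weak}), $\|f\|_{H^{1/4}}\le C|v|_\phi$. Then
\[
\bra{v\phi,f}-\tfrac12\bra{v,Kv}=\bra{R(v\phi),(v-e)f}=o_v(1)|v|_\phi^2,
\]
which is (\ref{taylor}).

By (\ref{weak}), the top of the spectrum outside a large fixed ball is at most $\gamma/2$. Apply (\ref{cut}) with $\chi=0$ on $D(0,\ell/2)$, $\chi=1$ outside $D(0,\ell)$, and $|\nabla\chi|\le2/\ell$. This gives $\|\chi\varphi\|_2^2\le C\ell^{-2}$. Applying (\ref{cut}) with $1-\chi$ completes the proof of (\ref{loc}). \fin

\head{Proof of Lemma \ref{rough}.} We have $I(V)=\sup_j\{\bra{f_j,V}-\int\Lambda(f_j)\}$. So any weak$*$ limit $V'$ of translates of $V^x$ has $I(V')\le a$. If $V''$ is a second limit, along translations whose distance to the first ones diverges, then $I(V')+I(V'')\le a$. By scaling,
\begin{equation}\label{scal}
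\Theta(\alpha V)=\alpha\Theta(V(\cdot/\sqrt\alpha)),\qquad I(V(\cdot/\sqrt\alpha))=\alpha^{d/2}I(V).
\end{equation}
Part 1 now follows from Lemmas \ref{compact} and \ref{min}. In part 2, Lemma \ref{compact} gives a limit $V'$ with $\Theta(V')\ge\gamma$ and $I(V')\le S$. It is a translate of $u$, and every $V''$ vanishes. This is the convergence for $\|\cdot\|_*$. \fin

\head{Proof of Lemma \ref{const}.} Write $\xi^z=\sum_j\xi(j)\chi_j$, where $\chi_j$ is the indicator of a cell of volume $1/n$, multiplied by $\psi(\cdot/n^2)$. Under $\P^*$, the law of $\xi(j)$ is tilted by $\theta_j=n\bra{\chi_j,w^2}$. The truncation produces only exponentially small errors below. Taylor's formula at the centers of the cells gives
\[
\sum_j\Lambda(\theta_j)=n\int\Lambda(w^2)-\frac n{24r^2}\int\rho|\nabla w^2|^2+O(nr^{-4}).
\]
Since $S=\bra{u,w^2}-\int\Lambda(w^2)$, we get
\[
\log\frac{d\P}{d\P^*}=-nS-\kappa\sqrt nU-\frac{r^{d-2}}{24}\int\rho|\nabla w^2|^2+o(1).
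\]

Let $\bar u$ be the average of $u$ on each cell. Then $\E^*\xi^z=\bar u+O(r^{-2})$ uniformly. By Poincar\'e's inequality on the cells, $|\bra{\bar u-u,f}|\le Cr^{-2}\|\nabla f\|_2$. Hence
\begin{equation}\label{mean}
\|\phi\,\E^*\eta\|_{H^{-1}}\le Cr^{d/2-2}\to0 .
\end{equation}
It follows that $k_n=n\sum_j\Lambda''(\theta_j)\bra{\chi_j,K\chi_j}+o(1)$.

The convolution kernel of $G=(\gamma-\frac12\Delta)^{-1}$ is in $L^2$, since $d\le3$. Two applications of the resolvent identity show that $R-G$ is the sum of $-G\phi\otimes\phi$ and of an operator $GAG$ with $A$ bounded on $L^2$. So $R-G$ has a bounded continuous kernel. In particular, $K$ is Hilbert--Schmidt. Up to a continuous function, $G(x)$ is $0$, $-\frac1\pi\log|x|$ or $1/(2\pi|x|)$ for $d=1,2,3$. Therefore
\[
\frac\kappa2k_n={\rm const}+o(1)+\Big(\int\rho w^2\Big)\int_{[0,1]^{2d}}G\Big(\frac{x-x'}r\Big)dx\,dx' .
\]
Here the smooth factors were frozen at the center of each cell. By symmetry, the resulting error is $O(r^{-2})$ times the last integral, and so tends to 0. Comparing with the definition of $b(r)$ ends the proof. \fin

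\head{Proof of Lemma \ref{clt}.} By Lindeberg's theorem and (\ref{mean}), the variables $\bra{\eta,f}$, $f\in\phi H^2$, converge jointly, together with their Laplace transforms. The eigenfunctions of $K$ with nonzero eigenvalue belong to $\phi H^2$. The variance of a quadratic form in bounded independent centered variables is at most a constant times its squared Hilbert--Schmidt norm. Truncating the spectral decomposition of $K$ thus gives the joint convergence of $Y$. Next, $|\eta|_\phi^2=\bra{\eta,K'\eta}$ with $K'=\phi(1-\Delta)^{-7/4}\phi$. The kernel of $K'$ is bounded by $C\phi(x)\phi(x')$, so $\E^*|\eta|_\phi^2\le C$. Hoeffding's inequality gives $\P^*[\|v\|_*>\epsilon]\le e^{-c(\epsilon)n}$ for large $n$. This proves part 1.

Up to a constant, $\kappa\sqrt nU=\sum\theta_j\xi(j)$. Let $\hat\mu$ be the characteristic function of $\xi(0)$. Under any product measure obtained from $\P$ by uniformly bounded tilts, the characteristic function of this sum at $\omega$ has modulus at most
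\[
\exp\Big(-c\sum_j\big(1-|\hat\mu(\omega\theta_j)|^2\big)\Big)\le e^{-c(\omega_0)n\omega^2},\qquad|\omega|\le\omega_0,
\]
for any fixed $\omega_0$ and large $n$. Indeed, the set $\{|\hat\mu|=1\}$ is discrete and $w$ is not constant. Fourier inversion gives the local limit theorem for test functions with compactly supported transform, hence for intervals \cite{St}. We apply it under $\P^*$ tilted by $e^{\bra{\eta,f}}$, where the mean of $U$ tends to $\bra{\rho f,\phi^2}$. This gives the limit of $\sqrt n\,\E^*[e^{\bra{\eta,f}};\sqrt nU\in J_n]$, and proves part 2 for linear statistics.

To treat quadratic forms, split the cells into three classes, according to the first coordinate of $j$ modulo 3. If $F\ge0$ does not depend on one of the classes, the Berry--Esseen theorem for that class gives
\[
\E^*[F;\sqrt nU\in J_n]\le Cn^{-1/2}\,\E^*[F].
\]
A quadratic form is a sum of six forms, each of which misses a class. Hence the second moment bounds used in part 1 hold under the conditioning, up to a constant. \fin

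\head{Proof of Lemma \ref{ui}.} {\em Coercivity.} The function $u$ takes its values in a compact set on which $H$ is smooth, and $H'(u)=w^2$, $H''(u)=1/\rho$. The second order condition for the constrained minimum $S$ says that $q\ge0$ on $(w^2)^\perp$. Assume that $q(v)=0$ with $v\perp w^2$. Then $v/\rho-\kappa Kv=2\lambda w^2$ for some $\lambda$. Put $f=R(wv)+\lambda w$. We get $v=2\rho wf$ and $(\gamma-\frac12\Delta-u)f=wv$, that is, $\LL f=0$. By regularity, $v$ is a combination of the $\rho\,\partial_iw^2$. So $q$ is positive definite on the functions orthogonal to $w^2$ and $\nabla w^2$. Since $K$ is compact, $q+\kappa Q_2$ is coercive for large $c_3$.

For $Q_1$, recall $\Phi$ from (\ref{Fa}). Taking $\alpha=(S/I(V))^{2/d}$ and using (\ref{scal}), we find
\[
I(V)+\kappa{\sf J}(V)\ge\Phi(I(V)),
\]
with equality at $V=u$. Expand this to second order along $u+\epsilon v$, with $v$ smooth and compactly supported. Since $\Phi'(S)=0$, we obtain
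\[
q(v)+\frac\kappa{\sigma^2}\bra{v,\phi^2+Ku}^2\ge\Phi''(S)\bra{v,w^2}^2 .
\]
This extends to $L^2$, and $\Phi''(S)>0$. Thus $q+\kappa Q_1\ge0$, and it can vanish only at a function $v$ orthogonal to $w^2$ and $\nabla w^2$ with $q(v)\le0$, that is, at 0. Coercivity follows again from compactness.

{\em Reduction to a nonnegative form.} Treat the two signs of $Y$ separately. We must then bound the exponential moment of $\frac12\bra{\eta,A\eta}-\frac12\E^*\bra{\eta,A\eta}$. Here $A$ is a positive combination of $K$ and $K'$, plus a finite rank operator built from functions of $\phi H^2$. By coercivity, $\sqrt\rho A\sqrt\rho\le1-c$ if $\epsilon_0$ is small. The operator $\sqrt\rho A\sqrt\rho$ has finitely many negative eigenvalues, with eigenfunctions in $\sqrt\rho\,\phi H^2$. Removing them increases the form and changes its mean by $O(1)$. So we may assume $A\ge0$.

Put $x_j=\xi(j)-\E^*\xi(j)$, ${\bf A}_{jk}=n\bra{\chi_j,A\chi_k}$ and ${\bf D}={\rm diag}(\Lambda''(\theta_j))$. The exponent equals
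\[
\tfrac12x\cdot{\bf A}x+\zeta^0\cdot x-\tfrac12{\rm tr}({\bf AD}),
\]
where $\|\zeta^0\|_{\ell^2}\to0$ by (\ref{mean}). The matrix ${\bf A}$ is nonnegative, with bounded Hilbert--Schmidt norm, and ${\bf D}^{1/2}{\bf A}{\bf D}^{1/2}\le1-c$. The description of the kernel of $R$ shows that ${\bf A}_{jj}$ is at most $Cn^{-2/3}$ times the maximum of $\phi^2$ on the cell. Hence $\sum_j{\bf A}_{jj}^{3/2}\le C$. Finally, since $H^{7/4}\subset L^\infty$,
\[
\|{\bf A}x\|_\infty\le C\|\phi(v-\E^*v)\|_{H^{-1/4}}=o_v(1)+o(1).
\]

{\em Gaussian linearization.} Let $\zeta$ be a Gaussian vector with mean $\zeta^0$ and covariance ${\bf A}$, and fix a small $\delta>0$. After tilting by $e^{\zeta\cdot x}$, its mean becomes $\zeta^0+{\bf A}x$. It has polynomially many coordinates, of variance $O(n^{-2/3})$. So on $\CC_z$, for $\delta_0$ small,
\[
e^{\frac12x\cdot{\bf A}x+\zeta^0\cdot x}\le2E\big[e^{\zeta\cdot x};\|\zeta\|_\infty\le\delta\big].
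\]
For $\|\zeta\|_\infty\le\delta$, Taylor's formula gives
\[
\E^*[e^{\zeta\cdot x}]\le e^{\frac12\zeta\cdot{\bf D}\zeta+CF(\zeta)^2},\qquad F(\zeta)^2=\sum_j\zeta_j^2\min(|\zeta_j|,\delta).
\]
Restricting $\sqrt nU$ to a unit interval multiplies this bound by $Cn^{-1/2}$, by the Berry--Esseen theorem under the tilted product measure.

Choose $p>1$ with $p(1-c)<1$. The Hilbert--Schmidt bound gives
\[
E\big[e^{\frac p2\zeta\cdot{\bf D}\zeta}\big]\le C\det(1-p{\bf AD})^{-1/2}\le Ce^{\frac p2{\rm tr}({\bf AD})}.
\]
On the other hand, $F$ is $2\sqrt\delta$-Lipschitz on $\ell^2$, and $E[F^2]\le C\sum_j({\bf A}_{jj}^{3/2}+|\zeta_j^0|^3)\le C$. By Gaussian concentration, $E[e^{CpF^2/(p-1)}]$ is bounded if $\delta$ is small. H\"older's inequality concludes. \fin

\head{Proof of Lemma \ref{br}.} For complex $\zeta$, let $\TT_{\zeta V}f(x)=E_x[e^{\zeta\int_0^1V(\beta_s)ds}f(\beta_1)]$. It acts on $L^\infty$, and on the space $L_c^\infty$ with norm $\|e^{c|x|}f\|_\infty$. We take $c$ so small that $\|\TT_0\|\le e^{\gamma/2}$ on both spaces and $u\in L_{2c}^\infty$. For $v=V-u$, the Markov property and (\ref{weak}) give
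\[
\sup_xE_x\Big(\int_0^1v(\beta_s)ds\Big)^2\le4\int_0^1\|{\sf p}_s*v\|_\infty ds=o_v(1).
\]
Hence $\|\TT_{\zeta V}-\TT_{\zeta u}\|=o_v(1)$ on both spaces, locally uniformly in $\zeta$.

The operator $\TT_{\zeta u}-\TT_0$ is compact from $L^\infty$ to $L_c^\infty$. So, outside the disc of radius $e^{\gamma/2}$, the spectrum of $\TT_{\zeta u}$ consists of isolated eigenvalues, whose generalized eigenfunctions lie in $L_c^\infty\subset L^2$. For $\zeta=1$, the eigenvalue $e^\gamma$ is simple and dominant, with projection $f\mapsto\phi\bra{\phi,f}$. For $\zeta=1+i\omega$ with $\omega\ne0$, the spectral radius is less than $e^\gamma$. Otherwise an eigenfunction would have modulus $\phi$, and $\omega\int_0^1u(\beta_s)ds$ would be determined modulo $2\pi$ by $(\beta_0,\beta_1)$. This is impossible, since $u$ is continuous and not constant.

By analytic perturbation, for $\zeta$ near 1 and $\delta_0$ small,
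\[
E_x\big[e^{\zeta\int_0^\tau V(\beta_s)ds}\big]=e^{\tau\lambda(\zeta)}\big(f_\zeta(x)+O(e^{-c\tau})\big),\qquad|f_\zeta(x)|\le Ce^{-c|x|}.
\]
Here $\lambda$ is analytic, and equals $\Theta(\zeta V)$ for real $\zeta$. As $\|v\|_*\to0$ and $\zeta\to1$, we have $f_\zeta\to\phi\int\phi$, $\lambda'(\zeta)\to y$ and $\lambda''(\zeta)\to\sigma^2$. So $\lambda'(\alpha)=y$ for some $\alpha=1+o_v(1)$, and ${\sf J}(V)=\alpha y-\lambda(\alpha)$ by convexity.

Let $O=\int_0^\tau V(\beta_s)ds-y\tau$, and consider the measure $\mu=e^{\tau{\sf J}(V)}E_x[e^{\alpha O};O\in\cdot\,]$. For small $\omega$, its Fourier transform is
\[
e^{\tau(\lambda(\alpha+i\omega)-\lambda(\alpha)-i\omega y)}\big(f_{\alpha+i\omega}(x)+O(e^{-c\tau})\big),
\]
and the first factor has modulus at most $e^{-c\tau\omega^2}$. By Esseen's inequality, $\sqrt\tau\mu$ gives mass at most $C(e^{-c|x|}+e^{-c\tau})$ to each unit interval. Integrating $e^{-\alpha o}$ over $o\ge0$ proves the first claim.

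When $\|v\|_*\to0$, the transform is exponentially small in $\tau$ on compact subsets of $\R\setminus\{0\}$. By Fourier inversion, $\sqrt\tau\mu$ converges vaguely to $\phi(x)(\int\phi)/(\sigma\sqrt{2\pi})$ times Lebesgue measure. This is the second claim for $F=1$. If $F$ depends on the path up to time $s$, the Markov property at time $s$ replaces $\phi(x)$ in this computation by
\[
E_x\big[F\,e^{\int_0^s(u(\beta_{s'})-\gamma)ds'}\phi(\beta_s)\big]=\phi(x)E_x^w[F].
\]
\fin

\end{document}
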